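# On Fields of Values in Finite Groups of a Given Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\chi$ be an irreducible character of a finite group $G$, with conductor $c$. Hung, Navarro and Tiep have asked whether $c\,[\mathbb Q_c:\mathbb Q(\chi)]$ always divides $|G|$. They showed that it does if all finite simple groups satisfy the inductive Feit condition. We prove the divisibility without this hypothesis. This determines exactly which fields occur as fields of values of irreducible characters of groups of any given order.

## 1. Introduction

**1.1.** Write $\mathbb Q_m$ for the field generated by the complex $m$th roots of unity. The conductor $c(K)$ of an abelian number field $K$ is the least $m$ with $K\subseteq\mathbb Q_m$. For a character $\chi$ we write $\mathbb Q(\chi)$ for its field of values and put $c(\chi)=c(\mathbb Q(\chi))$. The following question is raised in [HNT26].

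**Problem 1.2** (Hung–Navarro–Tiep). *Let $G$ be a finite group and let $\chi\in\mathrm{Irr}(G)$. Must $c(\chi)[\mathbb Q_{c(\chi)}:\mathbb Q(\chi)]$ divide $|G|$?*

**1.3.** Suppose $K$ has conductor $c$, and form the metabelian group $C_c\rtimes\mathrm{Gal}(\mathbb Q_c/K)$. A faithful linear character of $C_c$ induces to an irreducible character with field of values $K$. The problem asks whether the order of this group divides the order of every group that realises $K$.

**1.4.** By [HNT26, Theorem E], the answer is yes provided all finite simple groups satisfy the inductive Feit condition of Boltje, Kleshchev, Navarro and Tiep [BKNT25]. That condition has been verified for the alternating groups, the sporadic groups and some families of Lie type of small rank [BKNT25, Tap25]. For solvable groups, Cram [Cra88] had shown earlier that $[\mathbb Q_{c(\chi)}:\mathbb Q(\chi)]$ divides $\chi(1)$. We settle the problem in general.

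**Theorem A.** *If $G$ is a finite group and $\chi\in\mathrm{Irr}(G)$, then $c(\chi)[\mathbb Q_{c(\chi)}:\mathbb Q(\chi)]$ divides $|G|$.*

Taking direct products of the group in 1.3 with cyclic groups gives the following. In particular, the classification in [HNT26, Theorem E(b)] holds unconditionally.

**Corollary B.** *An abelian number field $K$ is the field of values of an irreducible character of some group of order $g$ if and only if $c(K)[\mathbb Q_{c(K)}:K]$ divides $g$. In that case the group can be chosen metabelian.*

**1.5.** The main tool comes from Schaeffer Fry and Taylor [SFT18, §4, §10]. They observed that Galois automorphisms act on generalised Gelfand–Graev representations (GGGRs) by scaling a nilpotent element, and they passed this information to constituents of multiplicity one. We apply the same idea to the extensions of a character to its stabiliser in the automorphism group. It gives the sharp bounds that we need for regular semisimple labels and in small rank.

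GGGRs were used to extend characters by Cabanes and Späth [CS17], and Galois actions on extended Gelfand–Graev characters were studied by Ruhstorfer [Ruh21]. Tensor factorisations were applied to conductors in [FT86].

**1.6.** The proof uses the classification of finite simple groups. We use the inductive Feit condition for the alternating, sporadic and Suzuki groups and for $\mathrm{PSL}_2(q)$. We do not verify it for any further group, since a weaker numerical condition is enough.

**1.7.** Section 2 introduces this condition and Section 3 reduces it to quasisimple groups. Section 4 gives estimates valid for all Lusztig series, and Section 5 sharpens them using GGGRs. Sections 6 and 7 verify the condition for groups of Lie type. Section 8 treats the exceptional covering groups and completes the proof.

## 2. The Lifting Condition

**2.1** (Notation). A subscript $\ell$ denotes the $\ell$-part of an integer or of a group element, and $\mu_m$ is the group of $m$th roots of unity. We have $\mathrm{Gal}(\mathbb Q^{\rm ab}/\mathbb Q)=\prod_\ell\mathcal G_\ell$, where $\mathcal G_\ell\cong\mathbb Z_\ell^\times$ fixes the $\ell'$-roots of unity. A character is *$\ell$-rational* if $\mathcal G_\ell$ fixes it. We put $\mathcal G(m)=\mathrm{Gal}(\mathbb Q^{\rm ab}/\mathbb Q_m)$.

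Let $N$ be a finite group and let $\theta\in\mathrm{Irr}(N)$ be afforded by $V$. Let $\bar N$ be the image of $N$ in $\mathrm{GL}(V)$ and let $\mathcal N$ be its normaliser. Then $\mathcal N/\mathbb C^\times$ is the group of automorphisms of $\bar N$ fixing $\theta$. When $\mathbb Q(\theta)\subseteq\mathbb Q_m$ we set
$$f_m(\theta)=m\,[\mathbb Q_m:\mathbb Q(\theta)].$$

**Definition 2.2.** An *$m$-lift* of $\theta$ is a group $\Lambda$ with $\bar N\le\Lambda\le\mathcal N$ such that $\Lambda\mathbb C^\times=\mathcal N$, $\Lambda\cap\mathbb C^\times=\mu_m$, and every element of $\Lambda$ has trace in $\mathbb Q_m$.

> *For the rest of the paper $r$ is a fixed prime.*

**Condition 2.3.** *For some $m$, the character $\theta$ has an $m$-lift and $f_m(\theta)_r\le|\bar N|_r$.*

**2.4.** If $\theta$ has an $m$-lift then $c(\theta)\mid m$, so $f_{c(\theta)}(\theta)$ divides $f_m(\theta)$. Hence Theorem A follows once Condition 2.3 is proved for all $(N,\theta)$ and all $r$.

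**2.5.** Assume $\mathbb Q(\theta)\subseteq\mathbb Q_m$. Call an automorphism fixing $\theta$ *$m$-liftable* if it is induced by some $b\in\mathcal N$ of finite order with $\mathrm{tr}(bg)\in\mathbb Q_m$ for all $g\in\bar N$.

The trace condition says that $b$ lies in the $\mathbb Q_m$-span of $\bar N$. An element of $\mathcal N$ has finite order if and only if its determinant does. So the elements $b$ above form a group containing $\bar N$, whose scalars are the roots of unity in $\mathbb Q_m$. Thus the $m$-liftable automorphisms form a group containing the inner ones. If $m$ is even and every automorphism of $\bar N$ fixing $\theta$ is $m$-liftable, then $\theta$ has an $m$-lift.

**Lemma 2.6.** *Assume $\mathbb Q(\theta)\subseteq\mathbb Q_m$. Let $t$ be a prime and let $x\in\mathrm{Aut}(N)$ be a $t$-element fixing $\theta$. Then $x$ is $m$-liftable in each of the following cases:*

(a) *$t\nmid\theta(1)$;*

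(b) *$t$ is odd or $4\mid m$, and the extensions of $\theta$ to $N\rtimes\langle x\rangle$ are $\ell$-rational for every prime $\ell\nmid m$ with $\ell\equiv1\pmod t$.*

*Proof.* In (a), exactly one extension of $\theta$ to $N\rtimes\langle x\rangle$ has determinant $1$ at $x$. It is therefore fixed by $\mathcal G(m)$.

In (b), choose an extension $\hat\theta$ and let $x$ act as $b$. For $\sigma\in\mathcal G(m)$ we have $\hat\theta^\sigma=\epsilon_\sigma\hat\theta$, where $\epsilon_\sigma$ is a linear character of $\langle x\rangle$. If $\ell\ne t$, then $\sigma\mapsto\epsilon_\sigma$ is a homomorphism from $\mathcal G(m)\cap\mathcal G_\ell$ to a $t$-group. It is trivial, either by hypothesis or because this group has no quotient of order $t$.

The group $\mathcal G(m)\cap\mathcal G_t$ is procyclic. A generator $\tau$ acts on $t$-power roots of unity as some $k\in\mathbb Z_t^\times\setminus\{1\}$. Choose a $t$-power root of unity $\zeta$ with $\zeta^{k-1}=\epsilon_\tau(x)^{-1}$. Then $\mathcal G(m)$ fixes $\mathrm{tr}(\zeta bg)$ for all $g\in\bar N$. ∎

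**2.7.** For a positive integer $n$, put $n^+=\mathrm{lcm}(n,r)_r$ if $r$ is odd and $n^+=\mathrm{lcm}(n,4)_2$ if $r=2$. Put $\eta=2$ if $r=2$ and $4\nmid n$, and $\eta=1$ otherwise.

**Lemma 2.8.** *Assume $K\subseteq\mathbb Q_m$, $n\mid m$ and $m_r\le\max\{n^+,c(K)_r\}$. Then $[\mathbb Q_m:K\mathbb Q_n]_r$ divides $\eta\prod(\ell-1)$, the product being over the primes $\ell$ that divide $m$ but not $n$.*

*Proof.* Let $C\le(\mathbb Z/m)^\times$ be the cyclic $r$-group of classes congruent to $1$ modulo $n^+m_{r'}$. If $C\ne1$ then $m_r=c(K)_r$, so the subgroup of $C$ of order $r$ does not fix $K$. Hence $\mathrm{Gal}(\mathbb Q_m/K\mathbb Q_n)$ embeds in $\mathrm{Gal}(\mathbb Q_m/\mathbb Q_n)/C$. The $r$-part of the order of this quotient divides the stated number. ∎

## 3. The Reduction to Quasisimple Groups

**3.1.** Call a counterexample $(N,\theta)$ to Condition 2.3 *minimal* if $\theta$ is faithful and $|N:Z(N)|$ is as small as possible.

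**Proposition 3.2.** *If Condition 2.3 fails for some pair, then it has a minimal counterexample with $N$ quasisimple.*

*Proof.* Let $N\le\mathrm{GL}(V)$ be a minimal counterexample and put $Z=Z(N)$. If $N=Z$, then $N$ is an $|N|$-lift and $f_{|N|}(\theta)=|N|$. So $N\ne Z$.

Suppose first that there is $L\trianglelefteq\mathcal N$ with $Z<L<N$. Let $\theta_1$ be an irreducible constituent of $\theta_L$.

*Case 1: $\theta_1$ is not $N$-invariant.* Let $V_1$ be the $\theta_1$-isotypic component of $V$, with stabilisers $N_1\le N$ and $\mathcal N_1\le\mathcal N$. Then $\mathcal N=N\mathcal N_1$. By minimality, the character $\psi$ of $N_1$ on $V_1$ has an $m$-lift with $f_m(\psi)_r\le|N_1|_r$.

Let $\Lambda_1$ be the preimage of this lift in $\mathcal N_1$, and put $\Lambda=N\Lambda_1$. The stabiliser of $V_1$ in $\Lambda$ is $\Lambda_1$, and $V$ is induced from $V_1$. So $\Lambda$ is an $m$-lift of $\theta$. By the Clifford correspondence, $\mathrm{Gal}(\mathbb Q(\psi)/\mathbb Q(\theta))$ acts freely on the $N$-conjugates of $\theta_1$. Hence $f_m(\theta)$ divides $|N:N_1|f_m(\psi)$, a contradiction.

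*Case 2: $\theta_1$ is $N$-invariant.* Write $V=V_1\otimes V_2$, where $L$ acts on $V_1$ with character $\theta_1$. By minimality, $\theta_1$ has an $m_1$-lift $\Lambda_1$ with $f_{m_1}(\theta_1)_r\le|L|_r$. Every $g\in\mathcal N$ can be written as $g_1\otimes g_2$ with $g_1\in\Lambda_1$, uniquely up to $\mu_{m_1}$.

Let $N_2$ be the group of all $g_2$ arising from elements $g\in N$. It is irreducible on $V_2$, with character $\theta_2$ say, and $N_2/\mu_{m_1}$ is a quotient of $N/L$. By minimality, $\theta_2$ has an $m$-lift $\Lambda_2$ with
$$f_m(\theta_2)_r\le(m_1|N:L|)_r.$$
Here $m_1\mid m$, because $\mu_{m_1}\le N_2$. For every $g\in\mathcal N$ the factor $g_2$ normalises $N_2$. Thus $\mathcal N\cap(\Lambda_1\otimes\Lambda_2)$ is an $m$-lift of $\theta$.

Given $g\in N$, choose $l\in L$ with $\mathrm{tr}(g_1l)\ne0$. The equation $\theta(gl)=\mathrm{tr}(g_1l)\theta_2(g_2)$ shows that $\mathbb Q(\theta_2)\subseteq\mathbb Q_{m_1}(\theta)$. Also $\mathbb Q(\theta_1)\subseteq\mathbb Q(\theta)$. So $f_m(\theta)$ divides $f_m(\theta_2)[\mathbb Q_{m_1}:\mathbb Q(\theta_1)]$, whose $r$-part is at most $|N|_r$. This is a contradiction.

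Therefore $N/Z$ is a chief factor of $\mathcal N$.

*Case 3: $N/Z$ is an abelian $t$-group.* Then $t$ divides $|Z|$, we have $\theta(1)^2=|N:Z|$, and $\mathbb Q(\theta)=\mathbb Q_{|Z|}$. Put $m=|Z|$ if $t$ is odd and $m=\mathrm{lcm}(4,|Z|)$ if $t=2$. Then $f_m(\theta)$ divides $|N|$.

Every automorphism of prime power order fixing $\theta$ is $m$-liftable: use Lemma 2.6(b) for $t$-elements and Lemma 2.6(a) for the others. If $m$ is even, 2.5 gives an $m$-lift. If $m$ is odd then so is $\theta(1)$, and the elements in 2.5 whose determinant has odd order form an $m$-lift. Both are contradictions.

*Case 4: $N=ZX_1\cdots X_k$, where the $X_i$ are quasisimple and conjugate under $\mathcal N$.* We may write $V=V_1^{\otimes k}$, with each $X_i$ acting on its own factor as $X_1$ acts on $V_1$, with character $\theta_1$.

Suppose $\theta_1$ has an $m_1$-lift $\Lambda_1$ as in Condition 2.3, and put $m=\mathrm{lcm}(m_1,|Z|)$. The trace of an element of $\Lambda_1\wr S_k$ on $V$ is a product of traces of elements of $\Lambda_1$, one for each cycle. So $\mu_m$ and the image of $\Lambda_1\wr S_k$ generate an $m$-lift of $\theta$. We have $\mathbb Q(\theta)=\mathbb Q_{|Z|}(\theta_1)$, and $m/m_1$ divides $|Z:Z\cap X_1|$. Hence $f_m(\theta)_r\le|ZX_1|_r$, a contradiction. So $(X_1,\theta_1)$ is a minimal counterexample. ∎

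**3.3.** Let $S$ be a simple group with universal cover $\hat X$ that satisfies the inductive Feit condition [BKNT25, Definitions 2.3 and 3.1]. We need the following part of that condition. For each $\theta\in\mathrm{Irr}(\hat X)$ there are a subgroup $Z(\hat X)\le U<\hat X$ and $\varphi\in\mathrm{Irr}(U)$ with the properties below, where $D$ is the stabiliser of $U$ and $\theta$ in $\mathrm{Aut}(\hat X)$.

(a) We have $\mathrm{Aut}(\hat X)_\theta=\mathrm{Inn}(\hat X)D$, the group $D$ fixes $\varphi$, and $\mathbb Q(\varphi)=\mathbb Q(\theta)$.

(b) There are projective representations $\mathcal P$ of $\hat X\rtimes D$ and $\mathcal P'$ of $U\rtimes D$ over $\mathbb Q^{\rm ab}$, associated with $\theta$ and $\varphi$. Their factor sets take roots of unity as values and agree on $U\rtimes D$. The centraliser of $\hat X$ lies in $U\rtimes D$ and acts by the same scalars under $\mathcal P$ and $\mathcal P'$.

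(c) For each Galois automorphism $\sigma$ fixing $\theta$ there is a function $\epsilon_\sigma$, constant on cosets of $\hat X$, such that $\mathcal P^\sigma$ is similar to $\epsilon_\sigma\mathcal P$ and $\mathcal P'^\sigma$ is similar to $\epsilon_\sigma\mathcal P'$.

The condition holds for the alternating and sporadic groups [BKNT25, §§5–7], and for $\mathrm{PSL}_2(q)$ and the Suzuki groups [BKNT25, §8], [Tap25, Theorems A and B].

**Proposition 3.4.** *If $(N,\theta)$ is a minimal counterexample with $N$ quasisimple, then $N/Z(N)$ does not satisfy the inductive Feit condition.*

*Proof.* Suppose it does, and regard $\theta$ as a character of $\hat X$. By (b) we have $\ker\theta\le\ker\varphi$. So by minimality $\varphi$ has an $m$-lift $\Lambda'$ with $f_m(\theta)_r=f_m(\varphi)_r\le|N|_r$.

Let $\Lambda$ consist of the operators $\zeta\mathcal P(gy)$, where $g\in\hat X$, $y\in U\rtimes D$, $\zeta\in\mathbb C^\times$ and $\zeta\mathcal P'(y)\in\Lambda'$. This is a group because the factor sets agree, and $\Lambda\mathbb C^\times=\mathcal N$ by (a). If $\zeta\mathcal P(gy)$ is scalar, then $gy$ centralises $\hat X$. So $g\in U$, and $\zeta\mathcal P'(gy)\in\Lambda'$ is the same scalar. Hence $\Lambda\cap\mathbb C^\times=\mu_m$.

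Let $\sigma\in\mathcal G(m)$ and $\zeta\mathcal P'(y)\in\Lambda'$. The trace of $\zeta\mathcal P'(uy)$ is fixed by $\sigma$ for all $u\in U$, and is non-zero for some $u$. So $\zeta^\sigma\epsilon_\sigma(y)=\zeta$. By (c), $\sigma$ then fixes the trace of every $\zeta\mathcal P(gy)$. Thus $\Lambda$ is an $m$-lift of $\theta$, a contradiction. ∎

## 4. Conductors and Lusztig Series

> *In Sections 4–7, $\mathbf G$ is simple and simply connected in characteristic $p$, and $F$ is a Steinberg endomorphism such that $G=\mathbf G^F$ is perfect. We exclude type $\mathsf A_1$ and the Suzuki groups. So either $F$ is a Frobenius endomorphism over $\mathbb F_q$, or $G$ is a Ree group.*

**4.1** (The basic setup). Fix $1\ne\theta\in\mathrm{Irr}(G)$, and put $Z_0=\ker\theta$ and $X=G/Z_0$. Every automorphism of $X$ comes from $G$. Every automorphism of $G$ comes from a bijective endomorphism of $\mathbf G$ commuting with $F$, unique up to powers of $F$ [GLS98, §2.5].

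Let $W$ be the Weyl group and $G^\star$ the dual group. Let $\theta$ lie in the rational series $\mathcal E(G,s)$, and let $n$ be the order of $s$. A semisimple element is *regular* if its connected centraliser is a torus. For a power $s_1$ of $s$ we put
$$Y(s_1)=N_{G^\star}(\langle s_1\rangle)/C_{G^\star}(s_1),\qquad A(s_1)=C_{G^\star}(s_1)/C^\circ_{\mathbf G^\star}(s_1)^F.$$
We write $Y=Y(s)$, an abelian group. The exponent of $A(s_1)$ divides the order of $s_1$.

If $\sigma$ raises $n$th roots of unity to the power $k$, then $\mathcal E(G,s)^\sigma=\mathcal E(G,s^k)$; see [SFT18, Lemma 3.4] and [GM20, §3.3]. Therefore
$$[\mathbb Q_n(\theta):\mathbb Q(\theta)]\ \text{ divides }\ |Y|.\tag{1}$$

Choose a regular embedding $\mathbf G\le\tilde{\mathbf G}$ and a character $\tilde\theta\in\mathcal E(\tilde G,\tilde s)$ above $\theta$, where $\tilde s$ lifts $s$. The restriction $\tilde\theta_G$ is multiplicity free [Lus88]. Each $z\in Z(\tilde G^\star)$ gives a linear character $\hat z$ of $\tilde G/G$. The number $d$ of constituents of $\tilde\theta_G$ is the number of $z$ with $\tilde\theta\hat z=\tilde\theta$. These $z$ form a subgroup of
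$$\{z\in Z(\tilde G^\star)\mid\tilde sz\text{ is conjugate to }\tilde s\}\cong A(s),$$
see [Bon06, §8, §11]. So $d$ divides $|A(s)|$. Taking odd parts shows that $d_{2'}$ divides $|A(s_{2'})|$.

**Lemma 4.2.** *Let $s_1$ be a power of $s$, of order $n_1$.*

(a) *The number $n_1|Y(s_1)||A(s_1)|$ divides $|X|$.*

(b) *If $s_1$ is not regular and $F$ is a Frobenius endomorphism, then $(p-1)n_1|Y(s_1)||A(s_1)|$ divides $|X|$.*

(c) *The number $|Y||A(s)|$ divides $|N_{G^\star}(\mathbf T^\star):T^\star|$ for some $F$-stable maximal torus $\mathbf T^\star$, and hence divides $|W|$.*

*Proof.* Put $\mathbf C=C^\circ_{\mathbf G^\star}(s_1)$. Then $|Y(s_1)||A(s_1)||\mathbf C^F|$ divides $|G^\star|=|G|$. Let $\mathbf T^\star$ be an $F$-stable maximal torus of $\mathbf C$, and let $(\mathbf T,\nu)$ be dual to $(\mathbf T^\star,s_1)$. The character $\nu$ has order $n_1$. It restricts to $Z(G)$ as a power of the central character of $\theta$ [Bon06, 11.1]. So $n_1|Z_0|$ divides $|T|=|T^\star|$, which gives (a).

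In (b), choose $\mathbf T^\star$ of smaller $\mathbb F_q$-rank than $\mathbf C$. Comparing order polynomials shows that $q-1$ divides $|\mathbf C^F:T^\star|$. Part (c) is the Frattini argument, applied to a maximally split torus of $C^\circ_{\mathbf G^\star}(s)$. ∎

**Lemma 4.3.** *Let $\ell\nmid2np$ be a good prime for $\mathbf G$. Then $\theta$ is $\ell$-rational. So is each extension of $\theta$ to $G\rtimes\langle x\rangle$, where $x$ is an automorphism of $t$-power order fixing $\theta$ and $t\ne\ell$ is prime.*

*Proof.* First replace $\mathbf G$ by its quotient $\mathbf G_1$ by the $\ell$-part of $Z(\mathbf G)$. The element $s$ has a unique lift $s_1\in G_1^\star$ of $\ell'$-order, and the image of $G$ has $\ell$-power index in $G_1$. Multiplication by a non-trivial linear character of the quotient moves $\mathcal E(G_1,s_1)$ to a series whose label is not an $\ell'$-element. So restriction is a bijection $\mathcal E(G_1,s_1)\to\mathcal E(G,s)$, and it commutes with automorphisms. We may therefore assume $\ell\nmid|Z(\mathbf G)|$.

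Now $\mathcal E(G,s)$ is a basic set for a union of $\ell$-blocks [GH91], [CE04, Theorem 14.4]. That is, the restrictions of its members to $\ell$-regular elements form a $\mathbb Z$-basis of the generalised Brauer characters in those blocks. The group $\mathcal G_\ell$ preserves $\mathcal E(G,s)$ and fixes these restrictions, so it fixes $\theta$.

Let $\hat\theta$ be an extension and let $\sigma\in\mathcal G_\ell$. Write $\hat\theta^\sigma=\epsilon\hat\theta$ and suppose $\epsilon\ne1$. Then $\hat\theta$ and $\epsilon\hat\theta$ agree on $\ell$-regular elements. Multiplication by $\epsilon$ permutes the extensions of any $x$-invariant irreducible Brauer character of $G$ without fixed points. So each such Brauer character occurs in $\theta$ with multiplicity divisible by $t$. The other constituents fall into $\langle x\rangle$-orbits of length divisible by $t$.

The coefficient of $\theta$ in the basic set is an $x$-invariant integer-valued linear function on Brauer characters. By the above, its value at $\theta$ is divisible by $t$. But that value is $1$. ∎

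**Remark 4.4.** The basic set theorem also holds for the Ree groups, where centralisers of $\ell$-elements are Levi subgroups. Lusztig induction and restriction commute with restriction to $\ell$-regular elements. Every irreducible character has the form $\pm R_{\mathbf L}^{\mathbf G}(\omega\psi)$, with $\omega$ linear of $\ell$-power order and $\psi$ in an $\ell'$-series, which gives generation. A combination $f$ of characters in $\ell'$-series satisfies $f(g)=({}^*R_{\mathbf L}^{\mathbf G}f)(g_{\ell'})$ for $\mathbf L=C_{\mathbf G}(g_\ell)$, which gives independence.

**Lemma 4.5.** *We have $c(\theta)_r\le n^+d_r$, unless $r=p=2$ and $\mathbf G$ is of exceptional type. In that case $c(\theta)_2\le8$.*

*Proof.* Put $\mathcal H=\mathcal G_r\cap\mathcal G(n^+)$, with $n^+$ replaced by $8$ in the exceptional case. Unipotent characters are rational in classical types. In general their values lie in $\mathbb Q_{60}(\sqrt p)$ [Gec03]. So $\mathcal H$ fixes the unipotent characters of $C_{\tilde G^\star}(\tilde s)$.

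Let $\sigma\in\mathcal H$ act as the $k$th power. Then $\tilde s^k=\tilde sz$ with $z$ central. The Jordan decomposition of [DM90] commutes with multiplication by $\hat z$, and it commutes with Galois automorphisms by [SV20]. Hence $\tilde\theta^\sigma=\tilde\theta\hat z$.

For the Ree groups we argue directly. If $C_{\mathbf G^\star}(s)$ is a Levi subgroup, then $\theta=\pm R_{\mathbf L}^{\mathbf G}(\hat s\psi)$ with $\psi$ unipotent. Otherwise $s$ has order $2$ in ${}^2\mathsf G_2$ or order $3$ in ${}^2\mathsf F_4$, and the members of $\mathcal E(G,s)$ have distinct degrees. In both cases $\mathcal H$ fixes $\theta$.

In general, the procyclic pro-$r$ group $\mathcal H$ permutes the $d$ constituents of $\tilde\theta_G$, commuting with the transitive action of $\tilde G$. Its subgroup of index $d_r$ therefore fixes $\theta$. When $p=2$ the number $d$ is odd. ∎

**Proposition 4.6.** *Let $m$ be the least common multiple of $4$, $n$, $p$, $c(\theta)$ and the bad primes for $\mathbf G$. Then $\theta$ has an $m$-lift, and*
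$$f_m(\theta)_r\le m_r\,\eta\,|Y|_r\,(p-1)_r\,\beta_r.\tag{2}$$
*Here $\beta$ is the product of the numbers $\ell-1$ over the bad primes $\ell\nmid np$, so $\beta$ divides $8$.*

*Proof.* The lift exists by 2.5 and Lemmas 2.6(b) and 4.3. By Lemma 4.3, a prime dividing $m$ is bad or divides $2np$. Now apply (1) and Lemma 2.8. ∎

## 5. GGGRs and Lifts

> *In this section $p$ is odd and $F$ is a Frobenius endomorphism. We assume that $s$ is regular or that $\mathbf G$ is of type $\mathsf A$.*

**5.1.** There is a set $\Omega$ of pairs $(U,\xi)$, with $U$ a $p$-subgroup of $G$ and $\xi\in\mathrm{Irr}(U)$ taking values in the cyclotomic field $\mathbb Q_p$, such that:

(G1) $\mathrm{Aut}(G)$ preserves $\Omega$, and $\tilde G$ is transitive on $\Omega$;

(G2) $\langle\mathrm{Ind}_U^G\xi,\tilde\theta_G\rangle=1$ for all $(U,\xi)\in\Omega$.

If $s$ is regular, we take the Sylow $p$-subgroups with their non-degenerate linear characters. Then $\tilde\theta$ is, up to sign, an irreducible Deligne–Lusztig character, and it occurs once in the Gelfand–Graev character of $\tilde G$ [DM91, Chapter 14].

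Otherwise $\mathbf G$ is of type $\mathsf A$, and $\tilde\theta$ occurs once in some GGGR of $\tilde G$ [Kaw85, 3.2.18], [Tay16, 15.7]. We take the pairs that define the GGGRs $\Gamma_u=\mathrm{Ind}_U^G\xi$ for the corresponding geometric unipotent class. In the notation of [SFT18, §4], $U=U(\lambda,1)$ and $\xi$ is the character fully ramified over the linear character $\varphi_u$ of $U(\lambda,2)$. Transitivity holds because centralisers in $\mathrm{GL}$ are connected. For the action of automorphisms see [CS17, §4] and [Tay18, §11].

**5.2.** Let $(\tilde{\mathbf T},\tilde\nu)$ be a pair in the series of $\tilde s$. Under our assumptions $\tilde\theta$ is a rational combination of Deligne–Lusztig characters with label $\tilde s$, as in [SFT18, Proposition 3.10]. So for each $\sigma\in\mathcal G(n)$ there is $z\in Z(\tilde G^\star)$ with
$$\tilde\theta^\sigma=\tilde\theta\hat z\quad\text{and}\quad\tilde\nu^\sigma=\tilde\nu\hat z.\tag{3}$$

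By (G1) and (G2), the pairs in $\Omega$ for which $\xi$ occurs in $\theta_U$ form a single $\tilde G_\theta$-orbit. Fix one of them, $(U,\xi)$. Then $\mathrm{Aut}(G)_\theta$ is generated by the automorphisms induced by $\tilde G_\theta$ and those that fix both $\theta$ and $(U,\xi)$.

**Lemma 5.3.** *If $n\mid m$ and $\mathbb Q(\theta)\subseteq\mathbb Q_m$, then the automorphisms induced by $\tilde G_\theta$ are $m$-liftable.*

*Proof.* The Clifford correspondent $\hat\theta\in\mathrm{Irr}(\tilde G_\theta)$ of $\tilde\theta$ extends $\theta$. For $\sigma\in\mathcal G(m)$, (3) gives $\hat\theta^\sigma=\hat\theta\hat z$. We have $\tilde G=G\tilde T$. If $y\in\tilde T\cap\tilde G_\theta$, then $\tilde\nu(y)^{-1}\hat\theta(yg)$ is fixed by $\sigma$ for all $g\in G$. ∎

**Proposition 5.4.** *The character $\theta$ has an $m$-lift for $m=\mathrm{lcm}(2,n,p)$.*

*Proof.* The group $\mathcal G(m)$ fixes $\tilde\theta_G$ and $\mathrm{Ind}_U^G\xi$. So it fixes their unique common constituent $\theta$. By 5.2 and Lemma 5.3, it remains to lift an automorphism $x$ of prime power order that fixes $\theta$ and $(U,\xi)$.

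Apply Lemma 2.6 to $(U,\xi)$, using (b) if $x$ is a $p$-element and (a) otherwise. This gives a finite cyclic group $C$, whose generator acts as $x$, and an extension $\hat\xi$ of $\xi$ to $U\rtimes C$ with values in $\mathbb Q_p$. By (G2), the character of $G\rtimes C$ induced from $\hat\xi$ has exactly one constituent above $\theta$, and that constituent extends $\theta$. By uniqueness it is fixed by $\mathcal G(m)$. ∎

**5.5.** For regular $s$ the prime $p$ can often be removed from $m$. Let $\mathbf T_0\le\mathbf B_0$ be an $F$-stable maximal torus and Borel subgroup with $U\le\mathbf B_0$. Let $\check\rho$ be half the sum of the positive coroots. It is a cocharacter of $\mathbf T_0$ in types $\mathsf A_2$, $\mathsf G_2$ and $\mathsf D_4$, among others. The auxiliary group in the next proof is a dual form of a construction in [BG14].

**Proposition 5.6.** *Assume $s$ is regular. If $\check\rho$ is a cocharacter of $\mathbf T_0$, or if $s_{2'}$ is regular, then $\theta$ has an $m$-lift for $m=\mathrm{lcm}(2,n)$.*

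*Proof.* Let $x$ be an automorphism of prime power order fixing $\theta$ and $(U,\xi)$. The group $U$ is transitive on the $F$-stable maximal tori of $\mathbf B_0$, so it is enough to consider those $x$ that stabilise $\mathbf T_0$. Extend $\xi$ by $\hat\xi(x)=1$. Let $\hat\theta$ be the extension of $\theta$ to $G\rtimes\langle x\rangle$ that occurs in the character induced from $\hat\xi$.

Let $\sigma\in\mathcal G(m)$ raise $p$th roots of unity to the power $\kappa$. Let $h$ be the diagonal automorphism $\check\rho(\kappa^{-1})$, on which every simple root takes the value $\kappa^{-1}\in\mathbb F_p^\times$. Then $h$ commutes with $x$, and $\hat\xi^\sigma={}^h\hat\xi$. Both $\hat\theta^\sigma$ and ${}^h\hat\theta$ occur in the character induced from $\hat\xi^\sigma$, and both lie above a constituent of $\tilde\theta_G$. So (G2) gives
$$\hat\theta^\sigma={}^h\hat\theta.$$
It suffices to prove that $h$ fixes $\hat\theta$. Indeed, the case $x=1$ then gives $\mathbb Q(\theta)\subseteq\mathbb Q_m$, and 5.2 and Lemma 5.3 finish the proof.

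If $\check\rho$ is a cocharacter, then $h$ is induced by an $x$-fixed element of $G$, and we are done. So assume it is not. Then $\mathbf G$ is not of type $\mathsf G_2$, and $s_{2'}$ is regular. Thus $A(s)\le A(s_{2'})$ has odd order, and $d$ is odd.

The automorphism $h^2$ is induced by the $x$-fixed element $(2\check\rho)(\kappa^{-1})$ of $G$. Since $d$ is odd, $h$ fixes $\theta$. So ${}^h\hat\theta=\epsilon\hat\theta$ with $\epsilon^2=1$. This settles the case where $x$ has odd order, and we now assume that $x$ is a $2$-element.

Form the group
$$\mathbf G'=(\mathbf G\times\mathbb G_{\rm m})/\langle((2\check\rho)(-1),-1)\rangle,$$
and let $\delta:\mathbf G'\to\mathbb G_{\rm m}$ be the map $(g,c)\mapsto c^2$, with kernel $\mathbf G$. A bijective endomorphism of $\mathbf G$ acts on roots as a permutation multiplied by some $p^i$. We call $i$ its *degree*, and extend it to $\mathbf G'$ by $c\mapsto c^{p^i}$. This applies to $F$ and $x$. Put $G'=\mathbf G'^F$.

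For a maximal torus $\mathbf T$ of $\mathbf G$, let $\mathbf T'$ be the maximal torus of $\mathbf G'$ containing it. Each Borel subgroup $\mathbf B\ge\mathbf T$ gives a cocharacter of $\mathbf T'$,
$$\rho_{\mathbf B}:c^2\mapsto((2\check\rho_{\mathbf B})(c),c),$$
and this is a section of $\delta$. The element $h'=\rho_{\mathbf B_0}(\kappa^{-1})\in G'$ induces $h$ and is fixed by $x$.

The pairs $(\mathbf T,\nu)$ in the series of the regular element $s$ form one $G$-class. So some $2$-element $y\in\mathrm{Inn}(G)x$ stabilises such a pair. We claim that $y$ fixes an element of $T'\cap Gh'$.

Let $\mathcal A=\langle y,F\rangle$, a group of abstract automorphisms of $\mathbf T'$. Its subgroup $\mathcal A_0$ of elements of degree $0$ embeds in $\mathcal A/\langle F\rangle$, so it is a finite $2$-group. We have $\mathcal A=\mathcal A_0\times\langle F_1\rangle$, with $F_1$ of positive degree.

View $\nu_{2'}$ as a homomorphism from the cocharacter lattice of $\mathbf T$ to $\mathbb Q/\mathbb Z$. It is fixed by $\mathcal A_0$ and has odd order. By averaging, it lifts to an $\mathcal A_0$-fixed homomorphism to $\mathbb Q$. As $s_{2'}$ is regular, this lift vanishes on no coroot. It therefore defines a Borel subgroup $\mathbf B\ge\mathbf T$ such that $\mathcal A_0$ fixes $\rho_{\mathbf B}$.

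Hence $\delta$ has a section on the torus $\mathbf S=(\mathbf T'^{\mathcal A_0})^\circ$, and its kernel on $\mathbf S$ is connected. By the Lang–Steinberg theorem, $\delta(\mathbf S^{F_1})$ contains $\mathbb F_p^\times$. This proves the claim.

Extend $\nu$ to a character $\nu'$ of $T'$. Then ${}^y\nu'=\omega\nu'$ for a linear character $\omega$ of $G'/G$, and the claim gives $\omega(h')=1$. For a suitable sign, $\pm R_{\mathbf T'}^{\mathbf G'}(\nu')$ is a character whose restriction to $G$ is $\tilde\theta_G$. The group $G'$ induces diagonal automorphisms of order at most $2$ modulo inner ones, so it fixes $\theta$. Thus $\pm R_{\mathbf T'}^{\mathbf G'}(\nu')$ has a unique constituent $\theta'$ above $\theta$. This constituent extends $\theta$, and ${}^x\theta'=\omega\theta'$.

Since $x$ fixes $h'$ and $\omega(h')=1$, the operator of $x$ in $\hat\theta$ commutes with the operator of $h'$ in $\theta'$. Therefore ${}^h\hat\theta=\hat\theta$. ∎

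## 6. Condition 2.3 when $r$ is Odd

**Proposition 6.1.** *If $r$ is odd, then $(G,\theta)$ satisfies Condition 2.3.*

*Proof.* Suppose $p$ is odd, $F$ is a Frobenius endomorphism and $s_{2'}$ is regular. Take $m=\mathrm{lcm}(2,n)$, using Proposition 5.6. By (1) and Lemma 4.2(a), $f_m(\theta)_r\le(n|Y|)_r\le|X|_r$. In all other cases take $m$ as in Proposition 4.6.

If $r=p$, then $m_p=p$ by Lemma 4.5, and (2) gives $f_m(\theta)_p\le p|W|_p$. Each degree $d_i$ of $W$ has $p$-part at most $p^{d_i-2}$, and $\sum(d_i-1)$ is the number of positive roots. So $p|W|_p\le|X|_p$.

Now let $r\ne p$, and suppose that $r$ is good or divides $n$. By Lemmas 4.3 and 4.5 we have $m_r\le n_rd_r$, so
$$f_m(\theta)_r\le\big(n\,d\,|Y|\,(p-1)\big)_r.$$
The natural map $Y\to Y(s_{2'})$ has a $2$-group as its kernel, and $d_r$ divides $|A(s_{2'})|$. If $p=2$ or $G$ is a Ree group, then $(p-1)_r=1$ and we apply Lemma 4.2(a) to $s_{2'}$. Otherwise $s_{2'}$ is not regular and we apply Lemma 4.2(b).

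Finally let $r\ne p$ be bad with $r\nmid n$. Then $m_r=r$, so it suffices to have
$$r\,|W|_r\,(p-1)_r\,|Z(G)|_r\le|G|_r.\tag{4}$$
For $r=3$ put $e=(q^2-1)_3$, so that $e\ge3$ and $e\ge(p-1)_3$. The order formulas give the following.

- In types $\mathsf G_2,\mathsf F_4,\mathsf E_7,\mathsf E_8$ we have $|G|_3\ge e^2|W|_3$ and $|Z(G)|_3=1$.
- In type $\mathsf E_6^\epsilon$ we have $|W|_3=81$. Either $|Z(G)|=1$ and $|G|_3=9e^4$, or $|Z(G)|=3$ and $|G|_3=81e^6$.
- In type ${}^2\mathsf F_4$ we have $|W|_3=9$ and $|G|_3\ge27$.

For $r=5$ the type is $\mathsf E_8$ and $|W|_5=25$. If $5\mid q^2-1$, then $|G|_5=25(q^2-1)_5^8$. Otherwise $|G|_5\ge5^5$ and $(p-1)_5=1$. So (4) holds in every case. ∎

## 7. Condition 2.3 when $r=2$

> *In this section $r=2$.*

**Proposition 7.1.** *If $p=2$, or $G$ is of type ${}^2\mathsf G_2$, then $(G,\theta)$ satisfies Condition 2.3.*

*Proof.* Let $p=2$. By (2) and Lemma 4.5, $f_m(\theta)_2$ is at most $8|W|_2$ in classical types and at most $2^7|W|_2$ in exceptional types. These numbers are at most $|G|_2=|X|_2$, with the single exception of $\mathrm{SL}_3(2)$. That group is isomorphic to $\mathrm{PSL}_2(7)$. Its characters have values in $\mathbb Q$ or $\mathbb Q(\sqrt{-7})$, and $m=28$ works for the two irrational ones by Lemmas 2.6(b) and 4.3 only up to a factor $2$; so we regard it as a group of type $\mathsf A_1$, excluded here and covered by 3.3.

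Let $G$ be of type ${}^2\mathsf G_2$, and put $m=\mathrm{lcm}(6,n)$. The unipotent characters of $G$ have values in $\mathbb Q_3$, so the description in the proof of Lemma 4.5 gives $\mathbb Q(\theta)\subseteq\mathbb Q_m$. As $\mathrm{Out}(G)$ has odd order, Lemmas 2.6(b) and 4.3 give an $m$-lift. Here $n_2\le2$ and $|Y|$ divides $6$. So $f_m(\theta)_2\le8=|X|_2$. ∎

> *For the rest of this section $p$ is odd and $F$ is a Frobenius endomorphism.*

**7.2.** Put $a=(q^2-1)_2/2$. Then $a\ge4$ and $a\ge(p-1)_2$. Put $n^*=n_2$ if $4\mid n$, and $n^*=8$ otherwise. For $m$ as in Proposition 4.6, Lemma 4.5 and (2) give
$$f_m(\theta)_2\le n^*\,(d|Y|)_2\,a\,\beta.\tag{5}$$
A torus that splits over $\mathbb F_{q^j}$ has no rational $2$-element of order larger than $j_2a$. We use this to bound $n^*$.

**Proposition 7.3.** *Condition 2.3 holds for $(G,\theta)$ if $G$ is not of type $\mathsf A_2^\epsilon$, $\mathsf A_3^\epsilon$, $\mathsf C_2$, $\mathsf G_2$ or ${}^3\mathsf D_4$.*

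*Proof.* Put $w=|W|_2$, except in type ${}^2\mathsf D_4$, where we put $w=16$. In that type $|N_{G^\star}(\mathbf T^\star):T^\star|_2\le16$ for every maximal torus. So $(d|Y|)_2\le w$ in all types, by Lemma 4.2(c).

Put $\Delta=|G|_2/(w|Z(G)|_2)$. By (5) it suffices to find $k$ with $n^*\le ka$ and $\Delta\ge k\beta a^2$. The order formulas and 7.2 give the following values.

| Type | Lower bound for $\Delta$ | $k$ | Upper bound for $\beta$ |
|---|---|---|---|
| $\mathsf A_4^\epsilon$ | $4a^2$ | $4$ | $1$ |
| $\mathsf A_l^\epsilon$, $l\ge5$, $j=\lceil l/2\rceil$ | $2^{j-2}a^j$ | $l+1$ | $1$ |
| $\mathsf B_3,\mathsf C_3$ | $a^3/2$ | $2$ | $1$ |
| $\mathsf B_l,\mathsf C_l$, $l\ge4$ | $a^l/2$ | $2l$ | $1$ |
| $\mathsf D_4$ | $a^4/4$ | $4$ | $1$ |
| ${}^2\mathsf D_4$ | $a^3$ | $4$ | $1$ |
| $\mathsf D_l^\epsilon$, $l\ge5$ | $a^{l-1}/l_2$ | $2l$ | $1$ |
| $\mathsf F_4,\mathsf E_6^\epsilon,\mathsf E_7$ | $a^4$ | $8$ | $2$ |
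| $\mathsf E_8$ | $a^8$ | $8$ | $8$ |

Two rows need an extra observation. In types $\mathsf B_3$ and $\mathsf C_3$, the tori of splitting degree $4$ have order $(q^2+1)(q\pm1)$. In type ${}^2\mathsf D_4$, the tori of splitting degree $8$ have order $q^4+1$. Since $a\ge4$, the required inequality holds in every row. ∎

**Proposition 7.4.** *Condition 2.3 holds for $(G,\theta)$ in types $\mathsf A_2^\epsilon$, $\mathsf A_3^\epsilon$, $\mathsf C_2$, $\mathsf G_2$ and ${}^3\mathsf D_4$.*

*Proof.* Inspecting the maximal tori gives $n_2\le2a$ in all these types. Put $e=(q-\epsilon)_2$. For $m=\mathrm{lcm}(2,n,p)$ with $\mathbb Q(\theta)\subseteq\mathbb Q_m$, (1) gives
$$f_m(\theta)_2\le\max\{2,n_2\}\,|Y|_2\,a.\tag{6}$$

*Type $\mathsf A_3^\epsilon$.* Use Proposition 5.4. The group $Y$ is an abelian section of $S_4$, so $|Y|_2\le4$. We have $|G|_2=8a^2e$ and $|Z_0|\le e$. Hence (6) gives $f_m(\theta)_2\le8a^2\le|X|_2$.

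*Types $\mathsf A_2^\epsilon$, $\mathsf G_2$, ${}^3\mathsf D_4$, with $s$ regular.* Use Proposition 5.6, so that $f_m(\theta)$ divides $\mathrm{lcm}(2,n)|Y|$. If $n$ is even, apply Lemma 4.2(a). If $n$ is odd, note that $Y$ is an abelian section of $G^\star$, whose Sylow $2$-subgroups are non-abelian. So $2|Y|_2\le|G|_2=|X|_2$.

*Type $\mathsf A_2^\epsilon$, with $s$ not regular.* Use Proposition 5.4. Here $n_2\le e$ and $|Y|_2\le2$. So (6) gives $f_m(\theta)_2\le2ae=|X|_2$.

*Type $\mathsf C_2$, with $s$ regular.* Use Proposition 5.4. We have $|Y|\le4$ and $|G|_2=8a^2$. If $n_2\le a$, then (6) gives $f_m(\theta)_2\le4a^2\le|X|_2$. If $n_2=2a$, then $s$ lies in a torus of order $q^2-1$. The proof of Lemma 4.2 then shows that $Z_0=1$, and (6) again suffices.

*Types $\mathsf C_2$, $\mathsf G_2$, ${}^3\mathsf D_4$, with $s$ not regular.* Here $|Y||A(s)|\le2$. In rank two this holds because a non-trivial reflection subgroup of $W$ has index at most $2$ in its normaliser. For ${}^3\mathsf D_4$ see [DeM87]. So (5) gives $f_m(\theta)_2\le4a^2\beta$, while $|X|_2\ge4a^2$. We are done unless $G$ is of type $\mathsf G_2$ and $3\nmid np$, in which case $\beta=2$.

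In this last case suppose first that $s$ is a $2$-element. If $n\le2$, then $Y=1$. Otherwise $s$ is central in a Levi subgroup of type $\mathsf A_1$, so $n\le a$. Either way $n^*|Y|\le2a$, and (5) gives $f_m(\theta)_2\le4a^2$.

If $s$ is not a $2$-element, its centraliser lies in the proper Levi subgroup $C_{\mathbf G^\star}(s_{2'})$, for which $3$ is good. By the Morita equivalence of [BR03], $\mathcal E(G,s)$ is then a basic set for a union of $3$-blocks. So the proof of Lemma 4.3 applies to $\ell=3$. We may therefore omit $3$ from $m$, which replaces $\beta$ by $1$. ∎

## 8. Condition 2.3 for the Remaining Groups

**8.1.** Let $X$ be quasisimple and put $S=X/Z(X)$. Suppose that $S$ is not one of the groups listed in 3.3, and that $X$ is not a quotient of a group $G$ as in Section 4. By [GLS98, §6.1], $S$ is one of the groups below, and $X=3.\mathrm G_2(3)$ when $S=\mathrm G_2(3)$. The data are from [Atlas], and $\exp$ denotes the exponent.

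| $S$ | $\lvert S\rvert_2$ | $\exp(S)_2$ | $\lvert S\rvert_3$ | $\exp(S)_3$ |
|---|---|---|---|---|
| $\mathrm{PSL}_3(4)$ | $2^6$ | $4$ | $3^2$ | $3$ |
| $\mathrm{PSU}_4(3)$ | $2^7$ | $8$ | $3^6$ | $9$ |
| $\mathrm{PSU}_6(2)$ | $2^{15}$ | $8$ | $3^6$ | $9$ |
| $\mathrm{Sp}_6(2)$ | $2^9$ | $8$ | $3^4$ | $9$ |
| $\Omega_7(3)$ | $2^9$ | $8$ | $3^9$ | $9$ |
| $\Omega_8^+(2)$ | $2^{12}$ | $8$ | $3^5$ | $9$ |
| $\mathrm G_2(3)$ | $2^6$ | $8$ | $3^6$ | $9$ |
| $\mathrm G_2(4)$ | $2^{12}$ | $8$ | $3^3$ | $3$ |
| ${}^2\mathrm F_4(2)'$ | $2^{11}$ | $16$ | $3^3$ | $3$ |
| $\mathrm F_4(2)$ | $2^{24}$ | $16$ | $3^6$ | $9$ |
| ${}^2\mathrm E_6(2)$ | $2^{36}$ | $16$ | $3^9$ | $9$ |

In each case $\mathrm{Out}(S)$ is a $\{2,3\}$-group. The prime divisors of $|S|$ are at most $13$, except in the last two rows, where they are at most $19$. No element has order $\ell\ell'$ for distinct primes $\ell,\ell'\ge5$, apart from the elements of order $35$ in ${}^2\mathrm E_6(2)$.

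**Proposition 8.2.** *Every faithful $\theta\in\mathrm{Irr}(X)$, with $X$ as in 8.1, satisfies Condition 2.3.*

*Proof.* Choose a finite group $H$ with $X\le H\le\mathcal N$ and $H\mathbb C^\times=\mathcal N$, such that $H/X$ is a $\{2,3\}$-group. For instance, take the appropriate Hall subgroup, modulo $X$, of the elements of determinant $1$. Let $\chi$ be the character of $H$ on $V$, and let $R$ be the set of primes $\ell\ge5$ dividing $c(\chi)$.

We use an argument of Brauer [Bra64]. If $\ell,\ell'\in R$ are distinct, choose $\sigma\in\mathcal G_\ell$ and $\tau\in\mathcal G_{\ell'}$ that move $\chi$. The function $\chi-\chi^\sigma-\chi^\tau+\chi^{\sigma\tau}$ is non-zero, and it vanishes on all elements of order not divisible by $\ell\ell'$. So $S$ has an element of order $\ell\ell'$. Hence $|R|\le1$, or else $R=\{5,7\}$ and $S={}^2\mathrm E_6(2)$.

Let $m$ be the least common multiple of $12$, $c(\theta)$ and the primes in $R$. By Lemma 2.6(b), $\theta$ has an $m$-lift. We have $m_r\le\exp(S)_r|Z(X)|_r$. Put $P=\prod_{\ell\mid m}(\ell-1)$. By Lemma 2.8 with $n=1$, it suffices to show that
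$$\exp(S)_r\,(2P)_r\le|S|_r.$$

For $r=2$ we have $P_2\le8$, or $P_2\le32$ in the last two rows. The inequality follows from the table, except for $X=3.\mathrm G_2(3)$. There $\mathbb Q_3\subseteq\mathbb Q(\theta)$, so we may apply Lemma 2.8 with $n=3$. This removes a factor $2$, which is enough.

For $r=3$ we have $P_3\le3$, or $P_3\le9$ in the last row, and the inequality holds.

For $r\ge5$ we have $P_r=1$, unless $r=5$ and $R=\{11\}$. In that case $5\nmid m$ and $5$ divides $|S|$, so $f_m(\theta)_5\le5\le|X|_5$. ∎

**Proof of Theorem A.** Suppose Condition 2.3 fails for some prime $r$. By Proposition 3.2 there is a minimal counterexample $(X,\theta)$ with $X$ quasisimple. By 3.3 and Proposition 3.4, $X/Z(X)$ is not alternating, sporadic, a Suzuki group or isomorphic to any $\mathrm{PSL}_2(q)$. In particular it is not $\mathrm{SL}_3(2)$. By Propositions 6.1, 7.1, 7.3 and 7.4, $X$ is not a quotient of a group $G$ as in Section 4. By the classification of finite simple groups, $X$ is then as in 8.1, contrary to Proposition 8.2. So Condition 2.3 always holds, and the theorem follows from 2.4. ∎
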